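\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ktop}{K_{\mathrm{top}}}
\newcommand{\OHdg}{\mathrm{O}_{\mathrm{Hdg}}}
\newcommand{\Dbcoh}{D^b_{\!\mathrm{coh}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
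\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Autoequivalences of Calabi--Yau complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a very general Calabi--Yau complete intersection of dimension $n \geq 4$ in a projective space, for instance a hypersurface of degree $n+2$. We prove a strong derived Torelli theorem for $X$ up to finite index: the Hodge isometries of topological K-theory that lift to autoequivalences of the derived category form a subgroup of finite index. We also prove that the group of autoequivalences is not finitely generated, so it is much larger than the monodromy group predicted by mirror symmetry. Both results come from spherical twists along ideal sheaves of elliptic curves.
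\end{abstract}

\maketitle

\section{Introduction}

A complete Torelli theorem has two halves. One says that a variety is determined by some invariant, and the other describes the symmetries of that invariant. For the derived category of a variety with ample or anti-ample canonical class both halves are due to A.~Bondal and D.~Orlov \cite{BO}.

For a smooth hypersurface $X \subset \P^{n+1}$ of degree $3 \leq d \leq n+2$ the natural invariant is the Kuznetsov component $\mathcal{A}_X \subset \Dbcoh(X)$, and much is known about the first half. D.~Huybrechts and J.~Rennemo \cite{HR} and D.~Pirozhkov \cite{Pi} recovered Fano hypersurfaces from $\mathcal{A}_X$ equipped with its rotation functor. In the Fano case the rotation functor has since been shown to be unnecessary if $d$ does not divide $n+2$ or if $d$ is large \cite{LRZ, LZ}, and G.~Ouchi proved that derived equivalent quintic threefolds are isomorphic \cite{Ou}. This paper is about the second half in the extreme case $d = n+2$, where $\mathcal{A}_X$ is the whole derived category. Our arguments apply equally to all Calabi--Yau complete intersections in projective spaces.

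For such a variety $X$ the evident autoequivalences of $\Dbcoh(X)$ are the automorphisms of $X$, the shift, the tensor product with $\O_X(1)$, and the spherical twist $T_{\O_X}$ of \cite{ST}. For a hypersurface, the last two compose to the rotation functor. According to a proposal of M.~Kontsevich (see \cite{Ho}) these two functors represent the monodromy of the mirror family. One would like to know how far this list is from generating the group $\Aut\,\Dbcoh(X)$. One would also like to know the image of the homomorphism
\begin{equation}
\label{eq:action}
\Aut\,\Dbcoh(X) \to \OHdg(X).
\end{equation}
Here $\OHdg(X)$ is the group of \emph{Hodge isometries}: the graded automorphisms of $\Ktop^0(X) \oplus \Ktop^1(X)$ which preserve the Euler form and the subspaces $\bigoplus_{p-q=k} H^{p,q}(X)$ of the complexification (see \cite[Sec.~2]{AT} and \cite[Prop.~5.39]{Hu06}). In dimension two both questions have been answered.

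\begin{theorem}[{\cite{Or97, HMS, BB}}]
\label{thm:k3}
Let $X$ be a projective K3 surface of Picard rank one. Then the image of \eqref{eq:action} has index two, and the group $\Aut\,\Dbcoh(X)$ is finitely generated.
\end{theorem}

In fact A.~Bayer and T.~Bridgeland \cite{BB} describe this group through the fundamental group of the K\"ahler moduli space. In higher dimensions the mirror monodromy can be Zariski dense and still have infinite index in the group of isometries; this happens for the quintic threefold \cite{BT} and for several fourfolds \cite{BN}. On a threefold, rigid rational curves provide additional spherical objects \cite{ST}. Starting from dimension four rational curves always move, and that source disappears. We show that nevertheless the first part of Theorem~\ref{thm:k3} survives up to finite index, while the second part fails.

\begin{theorem}[{= Theorem~\ref{thm:main}}]
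\label{thm:main intro}
Let $X$ be a very general Calabi--Yau complete intersection of dimension $n \geq 4$ in a complex projective space. Then:
\begin{enumerate}
\item the image of $\Aut\,\Dbcoh(X)$ in $\OHdg(X)$ has finite index;
\item neither $\Aut\,\Dbcoh(X)$ nor the kernel of \eqref{eq:action} is finitely generated.
\end{enumerate}
\end{theorem}

In particular, $\Aut\,\Dbcoh(X)$ is not generated by automorphisms, shifts and the monodromy over any moduli space of finite type. As an application of the first part, we show in Corollary~\ref{cor:stability} that on a general Calabi--Yau hypersurface of odd dimension at least five, almost every central charge satisfying one sign condition comes from a stability condition.

\begin{remark}
We do not compute the index in (1), and we do not give generators for $\Aut\,\Dbcoh(X)$. Our method also says nothing about Kuznetsov components of Fano hypersurfaces.
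\end{remark}

The proof starts from the fact that elliptic curves on a Calabi--Yau variety have expected dimension zero for every $n$. The structure sheaf of such a curve $C$ is never spherical, but its \emph{ideal sheaf} is, provided that the intermediate exterior powers of the normal bundle have no cohomology (Proposition~\ref{prop:spherical}). We call these curves nonresonant. To find them we specialize $X$ so that it contains a K3 surface with an elliptic pencil, and determine which members of the pencil deform. In a suitable limit they are the two roots of a quadratic equation, whose discriminant records the cross-ratio of four members of the pencil. This produces nonresonant curves of every degree $e \geq 6$. Curves of three consecutive degrees yield enough unipotent isometries to prove (1). A K3 surface with infinitely many pencils shows that the curves cannot all be defined over one finite extension of the field of definition of $X$, and this implies (2).

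Several of the ideas have a history. Producing rigid curves from K3 surfaces, and telling them apart by their monodromy, is the method of H.~Clemens \cite{Cl} for rational curves on the quintic. H.~Kley \cite{Kl} used K3 surfaces to construct rigid elliptic curves on complete intersection threefolds, and Z.~Ran \cite{Ran} studied rigid curves in higher dimensions by other degenerations. On fourfolds, rigid elliptic curves appear as isolated stable pairs in \cite{CMT}, which is close to the case $n = 4$ of Proposition~\ref{prop:spherical}. Zariski density of the cohomological action of autoequivalences is studied in \cite{Lu}. Proving arithmeticity by exhibiting a large part of a unipotent radical is the strategy used for hypergeometric groups in \cite{SV}.

\textbf{Structure of the paper}. Section~\ref{sec:spherical} introduces nonresonant curves and their spherical twists. Section~\ref{sec:k3} gives a criterion for a curve on a K3 surface to deform to a nonresonant curve, and Section~\ref{sec:existence} verifies this criterion. In Section~\ref{sec:isometries} we compute the action of the twists on K-theory and deduce Theorem~\ref{thm:main intro}.

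\textbf{Notation}. The ground field is $\CC$ unless another one is specified, and autoequivalences are exact and $\CC$-linear. An \emph{elliptic curve} is a smooth projective geometrically connected curve of genus one. We fix $\P = \P^m$ and integers $d_1, \ldots, d_c \geq 2$ with
\[
d_1 + \ldots + d_c = m+1, \qquad n := m-c \geq 4.
\]
We put $\mV = \bigoplus_\alpha \O_\P(d_\alpha)$ and regard $\A = H^0(\P, \mV)$ as an affine space over $\Q$, with function field $K = \Q(\A)$. The zero scheme of $f \in \A$ is denoted by $X_f$. A property holds for a \emph{general} (resp.\ \emph{very general}) $X = X_f$ if it holds for $f$ outside a finite (resp.\ countable) union of proper closed subsets of $\A(\CC)$.

\section{Elliptic curves and spherical objects}
\label{sec:spherical}

The following definition makes sense over any field of characteristic zero.

\begin{definition}
A vector bundle $M$ of rank $r$ with trivial determinant on an elliptic curve is \emph{nonresonant} if $H^0(\Lambda^q M) = 0$ for $0 < q < r$. An elliptic curve $C \subset X_f$ is \emph{nonresonant} if the map $df\colon N_{C/\P} \to \mV|_C$ is surjective and its kernel $N_{C/X_f}$ is nonresonant.
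\end{definition}

The determinant of $N_{C/X_f}$ is trivial by adjunction. By Riemann--Roch a nonresonant bundle also satisfies $H^1(\Lambda^q M) = 0$ for $0 < q < r$. Note that $X_f$ may be singular away from $C$.

\begin{proposition}
\label{prop:spherical}
Let $X = X_f$ be smooth of dimension $n$, and let $C \subset X$ be a nonresonant elliptic curve. Then the ideal sheaf $I_C$ is a spherical object of $\Dbcoh(X)$. The curve $C$ is determined by the spherical twist $T_{I_C}$.
\end{proposition}

\begin{proof}
Let $N = N_{C/X}$, a bundle of rank $n-1$. Local Koszul resolutions show that $\sExt^q(\O_C, \O_C) \cong \Lambda^q N$, that $\sExt^q(\O_C, \O_X) = 0$ for $q \neq n-1$, and that the natural map $\sExt^{n-1}(\O_C, \O_X) \to \sExt^{n-1}(\O_C, \O_C)$ is an isomorphism. Therefore $\sExt^q(I_C, \O_C) \cong \Lambda^{q+1} N$ for all $q \geq 0$, while $\sExt^q(I_C, \O_X)$ equals $\O_X$ for $q = 0$ and vanishes for $q \neq 0, n-2$. The map
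\[
\sExt^q(I_C, \O_X) \to \sExt^q(I_C, \O_C)
\]
is zero for $q = 0$ and an isomorphism for $q = n-2$. The long exact sequence associated with $0 \to I_C \to \O_X \to \O_C \to 0$ now gives
\[
\sExt^q(I_C, I_C) \cong
\begin{cases}
\O_X, & q = 0, \\
\Lambda^q N, & 1 \leq q \leq n-2, \\
0, & q \geq n-1.
\end{cases}
\]
The sheaves in the middle line have no cohomology. By the local-to-global spectral sequence $\Ext^\bullet(I_C, I_C) \cong H^\bullet(X, \O_X) = \CC \oplus \CC[-n]$. As $\omega_X$ is trivial, $I_C$ is spherical.

For a point $x \in X$ the object $T_{I_C}(\O_x)$ is the cone of $\mathrm{RHom}(I_C, \O_x) \otimes I_C \to \O_x$. The sum of the ranks of its cohomology sheaves is thus $\dim \Ext^\bullet(I_C, \O_x)$. This number is $1$ for $x \notin C$ and at least $n-1$ for $x \in C$.
\end{proof}

Next we let $f$ vary. Let $\mH$ be the Hilbert scheme, over $\Q$, of elliptic curves of all degrees in $\P$. For a curve $C$ of degree $e$ the bundle $N_{C/\P}$ is a quotient of $\O_C(1)^{m+1}$, so $H^1(N_{C/\P}) = 0$ and $\mH$ is smooth of dimension $(m+1)e$ at $C$. The spaces $H^0(C, \mV)$ have the same dimension and form a vector bundle on $\mH$. Each $f \in \A$ defines a section $\sigma_f$ of this bundle, whose zeros are the curves contained in $X_f$. The differential of $\sigma_f$ at a zero $C$ is
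\begin{equation}
\label{eq:differential}
H^0(df)\colon H^0(C, N_{C/\P}) \to H^0(C, \mV).
\end{equation}
Let $\mY \subset \mH \times \A$ be the scheme of pairs $(C, f)$ such that $C$ is a nonresonant curve on $X_f$. It is open in the zero scheme of the universal section, and \eqref{eq:differential} is bijective at its points. Hence \emph{the projection $\mY \to \A$ is \'etale}.

\begin{lemma}
\label{lem:specialization}
Suppose that all geometric points of the generic fibre of $\mY \to \A$ are defined over one finite extension of $K$. Then for every field $F \supset \Q$ and every $f \in \A(F)$, all nonresonant curves on $X_f \otimes_F \overline{F}$ are defined over one finite extension of $F$.
\end{lemma}

\begin{proof}
Let $\A'$ be the normalization of $\A$ in the given extension of $K$. The morphism $\mY \times_\A \A' \to \A'$ is \'etale and separated. Every connected component of its source is normal, hence integral, and by assumption it maps birationally to $\A'$. By Zariski's main theorem each component maps to $\A'$ by an open immersion. The point $f$ lifts to an $F'$-point of $\A'$ for some finite extension $F'$ of $F$, and the fibre over this point consists of $F'$-rational points.
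\end{proof}

\section{Elliptic pencils on K3 surfaces}
\label{sec:k3}

Since $m \geq 5$, we may fix a linear subspace $\P^5 \subset \P$. In this section and the next one, $S \subset \P^5$ is a smooth complete intersection of three quadrics. An \emph{elliptic pencil} on $S$ is a morphism $\pi\colon S \to \P^1$ whose general fibre $C_z = \pi^{-1}(z)$ is an elliptic curve, considered up to automorphisms of $\P^1$. A given $S$ has at most countably many of them.

\begin{lemma}
\label{lem:k3 existence}
For every $e \geq 6$ there is a surface $S$ with an elliptic pencil whose fibres have degree $e$. There is also a surface $S$ with infinitely many elliptic pencils.
\end{lemma}

\begin{proof}
Every even lattice of signature $(1, 1)$ or $(1, 2)$ is the Picard lattice of a projective K3 surface \cite[Cor.~2.9]{Mo}. Suppose that the lattice has no classes of square $-2$, and let $H$ be a primitive class with $H^2 = 8$. After a global change of sign $H$ is ample, and every primitive isotropic class of positive degree is the fibre class of an elliptic pencil \cite[Ch.~2]{Hu16}. If moreover no isotropic class has degree $1$, $2$ or $3$, then $H$ embeds the surface as a complete intersection of three quadrics \cite{SD}.

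For the first claim take the lattice with basis $H, E$, where $H^2 = 8$, $H \cdot E = e$ and $E^2 = 0$. We have $(xH + yE)^2 = 2x(4x + ye)$. The value $-2$ would force $ye = \pm 5$, which is impossible. An isotropic class has degree $ye$ or $4x$, so the conditions above hold.

For the second claim take $\Z^3$ with the quadratic form $8x_1x_2 - 4x_3^2$ and $H = (1,1,0)$. All intersection numbers are divisible by $4$, and the classes $(1, 2k^2, 2k)$ for $k \in \Z$ are primitive, isotropic and of positive degree.
\end{proof}

Fix an elliptic pencil on $S$, and put $N_S = N_{S/\P} \cong \O_S(2)^3 \oplus \O_S(1)^{m-5}$. For a smooth fibre $C = C_z$ we have $N_{C/S} \cong \O_C$ and an exact sequence
\begin{equation}
\label{eq:delta}
0 \to H^0(C, N_{C/S}) \to H^0(C, N_{C/\P}) \to H^0(C, N_S) \xrightarrow{\delta_z} H^1(C, N_{C/S}) \to 0.
\end{equation}

\begin{lemma}
\label{lem:delta}
There is a global section $\nu$ of the subbundle $N_{S/\P^5} = \O_S(2)^3 \subset N_S$ such that $\delta_z(\nu|_C) \neq 0$.
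\end{lemma}

\begin{proof}
Suppose not. Then every $\nu|_C$ lifts to $H^0(C, N_{C/\P^5})$, which means that $C$ extends as a divisor to every first order deformation of $S$ in $\P^5$. So the image of the Kodaira--Spencer map $H^0(N_{S/\P^5}) \to H^1(T_S)$ is orthogonal to the two linearly independent classes $c_1(\O_S(1))$ and $c_1(\O_S(C))$ in $H^1(\Omega^1_S) \cong H^1(T_S)^\vee$. On the other hand, its cokernel embeds in $H^1(T_{\P^5}|_S)$, and by the Euler sequence this space is isomorphic to $H^2(\O_S) = \CC$. This is a contradiction.
\end{proof}

Now extend scalars to a field $F_0 \supset \CC$. Let $f_0 \in \A(F_0)$ vanish on $S$, and let $b\colon N_S \to \mV|_S$ be its differential. Since $S$ is a complete intersection in $\P$, it is projectively normal and every morphism $b$ defined over $F_0$ arises in this way. Consider the open set of those $z$ for which $C_z$ is smooth and the induced map $b_z\colon H^0(C_z, N_S) \to H^0(C_z, \mV)$ is bijective. For $g \in \A(F_0)$ the formula
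\[
o_{b,g}(z) = \delta_z\big(b_z^{-1}(g|_{C_z})\big)
\]
defines a section of a line bundle on this set. It is the first obstruction to deforming $C_z$ together with $X_{f_0}$ in the direction $g$.

\begin{proposition}
\label{prop:persistence}
Let $z_0$ be an $F_0$-rational simple zero of $o_{b,g}$. Assume that the restriction of $b$ to $C_{z_0}$ is surjective and has nonresonant kernel. Then there is an $F_0[[\epsilon]]$-point of $\mH$ whose closed fibre is $C_{z_0}$ and whose generic fibre is a nonresonant curve on $X_{f_0 + \epsilon g}$.
\end{proposition}

\begin{proof}
Choose formal coordinates $x$ and $y = (y_1, y_2, \ldots)$ on $\mH$ at $C_{z_0}$ so that the pencil is the curve $y = 0$. The section $\sigma_{f_0}$ vanishes on this curve, so $\sigma_{f_0} = \sum y_i \phi_i$ for some sections $\phi_i$. By \eqref{eq:differential} and \eqref{eq:delta}, along the pencil the kernel of $d\sigma_{f_0}$ is the tangent line to the pencil, and its image is the kernel of $\delta_z b_z^{-1}$. Hence the $\phi_i$ are linearly independent, and we can complete them to a frame by one more section $\phi_0$. In this frame
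\[
\sigma_{f_0} = (0, y), \qquad \sigma_g = (G_0, G), \qquad \sigma_{f_0 + \epsilon g} = (\epsilon G_0,\, y + \epsilon G),
\]
and $G_0(x, 0)$ is equal to $o_{b,g}$ up to a unit. The system $G_0 = 0$, $y + \epsilon G = 0$ therefore has invertible Jacobian in $(x, y)$ at $x = y = \epsilon = 0$. By Hensel's lemma it has a solution over $F_0[[\epsilon]]$. Over $F_0((\epsilon))$ this solution is a zero of $\sigma_{f_0 + \epsilon g}$ with invertible differential.

On the resulting family of curves the map $d(f_0 + \epsilon g)$ is surjective, because it is so on the closed fibre. Its kernel is a vector bundle of rank $n-1$; let $N$ and $N_0$ be its restrictions to the generic and the closed fibre. We have just shown that $H^0(N) = 0$. Since $\Lambda^{n-2} N \cong N^\vee$, Riemann--Roch and Serre duality give $H^0(\Lambda^{n-2} N) = 0$.

The bundle $N_0$ is an extension of the nonresonant bundle $M = \ker(b|_{C_{z_0}})$ of rank $n-2$ by the trivial line bundle. So $\Lambda^q N_0$ is an extension of $\Lambda^q M$ by $\Lambda^{q-1} M$, and it has no sections for $2 \leq q \leq n-3$. By semicontinuity the same is true for $\Lambda^q N$.
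\end{proof}

\section{Existence of nonresonant curves}
\label{sec:existence}

We will apply Proposition~\ref{prop:persistence} to a small perturbation of a morphism $b^0$ whose kernel is a trivial bundle. In this situation the obstruction can be computed by residues.

Let $I$ be a set of $m-2$ indices, and put $a_i = 2$ for three of them and $a_i = 1$ for the others. The bundle $\mN = \bigoplus_{i \in I} \O_S(a_i)$ is isomorphic to $N_S$; we will choose an isomorphism later. We have $\sum a_i = m+1 = \sum d_\alpha$. Also $\sum (d_\alpha - 1) = n+1 \geq 5$, and hence $\sum \lfloor d_\alpha/2 \rfloor \geq 3$. Therefore there is a partition $I = I_1 \sqcup \ldots \sqcup I_c$ with $\sum_{i \in I_\alpha} a_i = d_\alpha$. Two distinct indices in the same part will be called \emph{adjacent}. Let $\be_i$ be the standard basis of $\CC^I$, and put
\[
W = \Big\{ w \in \CC^I : \sum_{i \in I_\alpha} w_i = 0 \text{ for all } \alpha \Big\}, \qquad \dim W = n-2 \geq 2.
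\]

Choose sections $s_i \in H^0(\O_S(a_i))$ whose divisors $D_i$ are smooth and pairwise transversal, and let $s_{(\alpha)} = \prod_{i \in I_\alpha} s_i$. Consider the complex
\begin{equation}
\label{eq:split}
0 \to W \otimes \O_S \xrightarrow{\iota} \mN \xrightarrow{b^0} \mV|_S \to 0,
\qquad \iota(w) = (w_i s_i)_i, \quad
b^0(\nu) = \Big( \sum_{i \in I_\alpha} \nu_i \frac{s_{(\alpha)}}{s_i} \Big)_\alpha.
\end{equation}
At a point lying on at most one $D_i$, the map $\iota$ is injective on the fibres and $b^0$ is surjective. By a count of ranks, \eqref{eq:split} is exact outside the finite set $\Sigma = \bigcup_{i \neq j} D_i \cap D_j$.

Fix a nonzero holomorphic $2$-form $\Omega$ on $S$. Given an elliptic pencil $\pi$, choose the coordinate on $\P^1$ so that $\infty \notin \pi(\Sigma)$, and let $B \subset \CC$ be the set of $z$ such that $C_z$ is smooth and disjoint from $\Sigma$. We identify $H^1(\O_{C_z})$ with $\CC$ by pairing with the form $\omega_z = \mathrm{Res}_{C_z}\, \Omega/(\pi - z)$. For $z \in B$ the complex \eqref{eq:split} gives an exact sequence
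\begin{equation}
\label{eq:rho}
0 \to W \xrightarrow{\iota} H^0(C_z, \mN) \xrightarrow{b^0_z} H^0(C_z, \mV) \xrightarrow{\rho_z} W \to 0.
\end{equation}
For adjacent indices $j, k \in I_\alpha$ and $\gamma \in H^0(\O_S(a_j + a_k))$, let $g_\gamma$ be the section of $\mV|_S$ whose $\alpha$-th component is $\gamma\, s_{(\alpha)}/(s_j s_k)$ and whose other components vanish.

\begin{lemma}
\label{lem:residues}
We have
\[
\rho_z(g_\gamma) = R_\gamma(z)\,(\be_j - \be_k), \qquad R_\gamma(z) = \sum_{p \in D_j \cap D_k} \frac{r_p(\gamma)}{z - \pi(p)},
\]
where the linear forms $r_p$ depend on $s_j$ and $s_k$, but not on the other $s_i$ or on $\pi$. Every collection of numbers with sum zero is equal to $(r_p(\gamma))_p$ for some $\gamma$.
\end{lemma}

\begin{proof}
The Koszul complex $\O_S \to \O_S(a_j) \oplus \O_S(a_k) \to \O_S(a_j + a_k)$ of $s_j$ and $s_k$ maps to \eqref{eq:split}, by $1 \mapsto \be_j - \be_k$ on the left and $\gamma \mapsto g_\gamma$ on the right. Hence $\rho_z(g_\gamma)$ is a multiple of $\be_j - \be_k$. The coefficient is the class of the \v{C}ech cocycle $\gamma/(s_j s_k)$ for the covering of $C_z$ by the complements of $D_j$ and $D_k$. Up to a universal sign, this is the sum of the residues of $\gamma\,\omega_z/(s_j s_k)$ at the points of $C_z \cap D_j$.

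Let $\eta$ be the residue of $\gamma\,\Omega/(s_j s_k)$ along $D_j$. It is a $1$-form on $D_j$ with at most simple poles on $D_j \cap D_k$. It suffices to prove the formula when $C_z$ is transversal to $D_j$. Taking the two residues in the opposite order, we obtain, up to sign, the sum of the residues of $\eta/(\pi - z)$ at the points of $C_z \cap D_j$. All other poles of this form lie on $D_j \cap D_k$. The residue theorem on $D_j$ gives the formula with $r_p(\gamma) = \pm \mathrm{Res}_p\, \eta$, again with a universal sign.

Since $H^1(\O_S(a_k)) = 0$, every section of $\omega_{D_j}(D_j \cap D_k)$ occurs as $\eta$. The curve $D_j$ is connected, so the only relation between the residues is that their sum is zero.
\end{proof}

We now make all choices generic, simultaneously for all elliptic pencils on $S$.

\begin{lemma}
\label{lem:choice of s}
A very general tuple $s = (s_i)$ has the following properties.
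\begin{enumerate}
\item For adjacent $j, k$ there are points $p_1, \ldots, p_4 \in D_j \cap D_k$ such that for every elliptic pencil $\pi$ the four values $\pi(p_1), \ldots, \pi(p_4)$ are distinct, and different pencils give different cross-ratios.
\item For every pencil, all adjacent $j, k$ and every $i \neq j, k$, there is a section $\gamma'$ of $\O_S(a_j + a_k - a_i)$ with $R_{s_i \gamma'} \neq 0$.
\item For every pencil and every $i$, there is a morphism $\psi\colon \O_S(a_i) \to N_S$ such that $\delta_z(\psi(s_i)) \neq 0$ for general $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As a function of $p_4$, the cross-ratio is a fractional linear transformation of $\pi(p_4)$, so this function determines the pencil. Hence a very general point of $S^4$ has the required property. The tuples $(p_1, \ldots, p_4, s)$ in which the four points are linearly independent and are zeros of $s_j$ and $s_k$ form a vector bundle over an open subset of $S^4$. This irreducible variety is generically finite over the space of all $s$. It dominates that space, since $D_j \cap D_k$ is a reduced complete intersection in $\P^5$ with at most two linear equations, and so spans at least a $\P^3$. Thus a very general $s$ comes from a very general point of $S^4$.

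Conditions (2) and (3) are open in $s$ for a fixed pencil and fixed indices, so it is enough to satisfy them one at a time.

(2) Take $s_j$ and $s_k$ as in (1). By Lemma~\ref{lem:residues} the linear map $\gamma \mapsto R_\gamma$ is nonzero. Since $a_i \leq 2 \leq a_j + a_k$, the products $s_i \gamma'$ span $H^0(\O_S(a_j + a_k))$ as $s_i$ and $\gamma'$ vary. So a general $s_i$ has the required property.

(3) As $s_i$ and $\psi\colon \O_S(a_i) \to \O_S(2)^3$ vary, the sections $\psi(s_i)$ span $H^0(\O_S(2)^3)$. It remains to apply Lemma~\ref{lem:delta}.
\end{proof}

Fix such a tuple $s$ and a pair of adjacent indices $j_0, k_0$, which exists because $W \neq 0$. For a morphism $\beta\colon \mN \to \mV|_S$ and $z \in B$ put
\[
A_z = \rho_z \circ \beta \circ \iota \in \mathrm{End}(W).
\]

\begin{lemma}
\label{lem:choice of beta}
Let $\beta$ be very general, and let $\theta\colon \mN \to N_S$ be a very general isomorphism. Then for every elliptic pencil there is a dense open subset $B' \subset B$ such that for all $z \in B'$:
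\begin{enumerate}
\item for $0 < q < n-2$ the derivation of $\Lambda^q W$ induced by $A_z$ is invertible, and in particular $A_z$ is invertible;
\item $\delta_z\big(\theta \iota A_z^{-1}(\be_{j_0} - \be_{k_0})\big) \neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are open in $(\beta, \theta, z)$, so it is enough to find one such triple for each pencil. Take a general $z \in B$.

Mark one index $k_\alpha$ in each part $I_\alpha$. The vectors $\be_j - \be_{k_\alpha}$, for all $\alpha$ and all unmarked $j \in I_\alpha$, form a basis of $W$. The dual basis consists of the coordinates $w_i$ with $i$ unmarked. Let $i \neq j$ be unmarked indices with $j \in I_\alpha$, and take $\gamma'$ from Lemma~\ref{lem:choice of s}(2) for $i$, $j$ and $k = k_\alpha$. Let $\beta$ have just one nonzero entry, the map $\O_S(a_i) \to \O_S(d_\alpha)$ given by $\gamma' s_{(\alpha)}/(s_j s_k)$. Then $\beta\iota(w) = w_i\, g_{s_i \gamma'}$, and by Lemma~\ref{lem:residues}
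\[
A_z(w) = R_{s_i \gamma'}(z)\, w_i\, (\be_j - \be_{k_\alpha}).
\]
As $A_z$ is linear in $\beta$, we can obtain every matrix with zero diagonal. Choose $\beta$ so that all off-diagonal entries are equal to $1$. The eigenvalues of this matrix are $n-3, -1, \ldots, -1$. The eigenvalues of the induced derivation of $\Lambda^q W$ are $-q$ and $n-2-q$, which proves (1).

Let $w = A_z^{-1}(\be_{j_0} - \be_{k_0})$, and pick $i$ with $w_i \neq 0$. The linear map $\theta \mapsto \delta_z(\theta \iota w)$ on $\Hom(\mN, N_S)$ does not vanish on the composition of the $i$-th projection with the morphism $\psi$ from Lemma~\ref{lem:choice of s}(3). Hence it does not vanish on a general isomorphism.
\end{proof}

Fix such $\beta$ and $\theta$, and fix points $p_1, \ldots, p_4 \in D_{j_0} \cap D_{k_0}$ as in Lemma~\ref{lem:choice of s}(1). Let $u, t, \epsilon$ be indeterminates. By Lemma~\ref{lem:residues}, applied to the pair $j_0, k_0$, there is a section $\gamma$ defined over $\CC(u)$ for which $r_p(\gamma)$ takes the values $1, -1, u, -u$ at $p_1, \ldots, p_4$ and vanishes at the other points. Let $g \in \A(\CC(u))$ be a lift of $g_\gamma$. Let $f_0 \in \A(\CC(t))$ be a section vanishing on $S$ with differential $b = (b^0 + t\beta) \circ \theta^{-1}$. Put
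\[
F = \CC(u)((t))((\epsilon)), \qquad f = f_0 + \epsilon g \in \A(F).
\]
The section $f$ does not depend on the choice of a pencil. For an elliptic pencil $\pi$ write $z_i = \pi(p_i)$, and put
\[
\kappa_\pi = \frac{(z_1 - z_3)(z_2 - z_4)}{(z_1 - z_4)(z_2 - z_3)}, \qquad
\Delta_\pi = u^2 + 2\,\frac{1 + \kappa_\pi}{1 - \kappa_\pi}\, u + 1.
\]
Since $\kappa_\pi \neq 0, 1, \infty$, the polynomial $\Delta_\pi$ has two distinct roots. The numbers $\kappa_\pi$ are pairwise distinct, so these polynomials are pairwise coprime.

\begin{proposition}
\label{prop:curves}
For every elliptic pencil $\pi$ on $S$ there is a nonresonant curve on $X_f$, of the same degree as the fibres of $\pi$, which is defined over $F(\sqrt{\Delta_\pi})$ but not over $F$.
\end{proposition}

\begin{proof}
We first compute the obstruction. The terms of \eqref{eq:rho} form vector bundles on the affine curve $B'$. Split this sequence, and identify the complements of $W$ in the two middle terms by means of $b^0$. In the resulting block form
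\[
(b^0 + t\beta)_z =
\begin{pmatrix} 1 + t\,* & t\,* \\ t\,* & tA_z \end{pmatrix} =
\begin{pmatrix} 1 & 0 \\ 0 & t \end{pmatrix}
\begin{pmatrix} 1 + t\,* & t\,* \\ * & A_z \end{pmatrix}.
\]
The last factor is invertible along $t = 0$. Hence $t\,(b^0 + t\beta)_z^{-1}$ is regular in a neighbourhood of $B' \times \{0\}$, and its value at $t = 0$ is $\iota A_z^{-1} \rho_z$. It follows that $t \cdot o_{b,g}$ is regular there as well, and by Lemma~\ref{lem:residues}
\begin{equation}
\label{eq:leading term}
(t \cdot o_{b,g})|_{t = 0} = \delta_z\big(\theta \iota A_z^{-1}(\be_{j_0} - \be_{k_0})\big) \cdot R_\gamma(z).
\end{equation}
The first factor has no zeros on $B'$. The second one is
\[
R_\gamma = \frac{1}{P_1} + \frac{u}{P_2}, \qquad \text{where} \quad
P_1 = \frac{(z - z_1)(z - z_2)}{z_1 - z_2}, \quad P_2 = \frac{(z - z_3)(z - z_4)}{z_3 - z_4}.
\]
The quadratic polynomial $P_2 + uP_1$ in $z$ has discriminant
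\[
u^2 + 2\,\frac{(z_1 + z_2)(z_3 + z_4) - 2z_1z_2 - 2z_3z_4}{(z_1 - z_2)(z_3 - z_4)}\, u + 1 = \Delta_\pi.
\]
Let $\zeta$ be one of its roots. It generates the quadratic extension $L = \CC(u, \sqrt{\Delta_\pi})$ of $\CC(u)$. In particular $\zeta \notin \CC$, so $\zeta$ is an $L$-point of $B'$, and it is a simple zero of \eqref{eq:leading term}. By Hensel's lemma it lifts to a series $z(t) \in L[[t]]$ which is a simple zero of $o_{b,g}$ over the field $F_0 = L((t))$.

Next we check the hypothesis of Proposition~\ref{prop:persistence} on the kernel. Consider the curve $C_{z(t)}$ over $L[[t]]$. On this curve \eqref{eq:split} is exact and $b^0 + t\beta$ is surjective; let $\mathcal{M}$ be the kernel of the latter map. On each member $U_a$ of an affine open covering choose $\psi_a\colon W \otimes \O \to \mN$ with $b^0 \psi_a = \beta\iota$. The maps $\iota - t\psi_a$ trivialize $\mathcal{M}$ modulo $t^2$. The transition matrices are $1 + t\,c_{ab}$, where $\iota\, c_{ab} = \psi_a - \psi_b$. By the definition of the connecting map $\rho_\zeta$, the cocycle $(c_{ab})$ modulo $t$ represents $A_\zeta \in \mathrm{End}(W) \otimes H^1(\O_{C_\zeta})$. So a section of $\Lambda^q \mathcal{M}|_{C_\zeta} = \Lambda^q W \otimes \O_{C_\zeta}$ lifts modulo $t^2$ only if it is killed by the derivation induced by $A_\zeta$. For $0 < q < n-2$ such a section is zero by Lemma~\ref{lem:choice of beta}(1). A nonzero section of $\Lambda^q \mathcal{M}$ on the generic fibre could be multiplied by a power of $t$ to become regular and nonzero modulo $t$. Hence there is none, and the generic fibre of $\mathcal{M}$ is nonresonant.

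Proposition~\ref{prop:persistence} now gives an $F_0[[\epsilon]]$-point of $\mH$ whose generic fibre is a nonresonant curve on $X_f$, defined over $F_0((\epsilon)) = F(\sqrt{\Delta_\pi})$. The Galois involution moves $\zeta$, so it moves $z(t)$ and the closed fibre $C_{z(t)}$ of this point. Since $\mH$ is separated, it also moves the generic fibre.
\end{proof}

\begin{theorem}
\label{thm:curves}
For every $e \geq 6$ a general $X$ contains a nonresonant elliptic curve of degree $e$. There is no finite extension of $K$ over which all geometric points of the generic fibre of $\mY \to \A$ are defined.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:k3 existence} and Proposition~\ref{prop:curves}, the part of $\mY$ parametrizing curves of degree $e$ is nonempty. It is \'etale over $\A$, so its image is open and dense.

For the second claim take a surface $S$ with infinitely many elliptic pencils. For $\pi \neq \pi'$ the product $\Delta_\pi \Delta_{\pi'}$ is not a square in $\CC(u)$, and hence not a square in $F$. So the fields $F(\sqrt{\Delta_\pi})$ are pairwise distinct, and no finite extension of $F$ contains all of them. The claim follows from Proposition~\ref{prop:curves} and Lemma~\ref{lem:specialization}.
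\end{proof}

\section{Spherical twists and Hodge isometries}
\label{sec:isometries}

From now on $X$ is a smooth complete intersection over $\CC$, with hyperplane class $h$. Its topological K-theory is torsion free, and we embed it in rational cohomology by the Chern character. By the Lefschetz theorem
\[
H^\bullet(X, \Q) = V \oplus H^n_{\mathrm{prim}}(X, \Q), \qquad V = \Q[h]/(h^{n+1}).
\]
This decomposition is orthogonal for the Euler form $\chi$, and the restriction of $\chi$ to $V$ is nondegenerate and $(-1)^n$-symmetric. Put $V_\Z = V \cap \Ktop^0(X)$. The tensor product with $\O_X(1)$ acts on $V$ as multiplication by $\exp(h)$. The twist along a spherical object of class $v \in V$ acts by
\[
\tau_v(x) = x - \chi(v, x)\, v.
\]

Let $\ell \in H^{2n-2}(X, \Q)$ be the class of degree one, and for $k \in \Z$ put
\[
v_k = \exp(kh), \qquad \ell_k = \exp(kh)\,\ell = \ell + k \cdot [\mathrm{pt}].
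\]
Then $\chi(v_j, \ell_k) = k - j$. The classes $\ell_k$ span the plane $\Pi = h^{n-1} V$. This plane is isotropic, and $\Pi^\perp = h^2 V$. By Grothendieck--Riemann--Roch, the ideal sheaf of an elliptic curve of degree $e$ has class $v_0 - e\ell_0$.

We need the following criterion of Y.~Benoist and S.~Miquel, which extends earlier results of T.~N.~Venkataramana and H.~Oh.

\begin{theorem}[{\cite{BM}}]
\label{thm:bm}
Let $G$ be a simple real algebraic group of real rank at least two, and let $U$ be the unipotent radical of a proper parabolic subgroup defined over $\R$. A discrete Zariski dense subgroup of $G(\R)$ which contains a lattice of $U(\R)$ is a lattice in $G(\R)$.
\end{theorem}

\begin{proposition}
\label{prop:arithmetic}
Suppose that $X$ contains nonresonant elliptic curves of three consecutive degrees. Let $\Gamma$ be the group of isometries of $V_\Z$ generated by $\exp(h)$ and by the twists along their ideal sheaves. Then $\Gamma$ has finite index in $\Aut(V_\Z, \chi)$.
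\end{proposition}

\begin{proof}
Let $G$ be $\mathrm{SO}(V)$ for even $n$ and $\mathrm{Sp}(V)$ for odd $n$. This group is simple, and it has real rank at least two because $\Pi$ is isotropic. Let $U \subset G$ be the unipotent radical of the stabilizer of $\Pi$. It consists of the isometries acting trivially on $\Pi$ and on $\Pi^\perp/\Pi$.

\emph{Step 1: more twists.} For $a \in \Z$ let $T_a = \tau_{v_0 - a\ell_0}$. We have $\chi(v_0 - a\ell_0, v_0 - a'\ell_0) = 1 + (-1)^n$ for all $a, a'$. If $n$ is even, this gives $T_a T_{a'} T_a^{-1} = T_{2a - a'}$. If $n$ is odd, it gives $(T_a - 1)(T_{a'} - 1) = 0$; since $T_a$ is a quadratic polynomial in $a$, we get $T_{a+3} T_{a+2}^{-3} T_{a+1}^3 T_a^{-1} = 1$. In both cases three consecutive operators $T_a$ generate all the others. Conjugating by powers of $\exp(h)$, we see that $\Gamma$ contains $\tau_{v_k}$ and $\tau_{v_k - \ell_k}$ for all $k$.

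\emph{Step 2: a lattice in $U(\R)$.} Put $E_k = \tau_{v_k}^{-1} \tau_{v_k - \ell_k} \in \Gamma$. As $\tau_{v_k}$ fixes $\ell_k$, we have
\[
E_k(x) = x + \chi(v_k, x)\,\ell_k \qquad \text{for } x \in \Pi^\perp.
\]
In particular $E_0^2(\ell_{-1}) = \ell_{-1} - 2\ell_0 = -\ell_1$. For $x \in \Pi^\perp$ it follows that
\[
E_0^2 E_{-1}^{-1} E_0^{-2}(x) = x + \chi(v_{-1}, E_0^{-2} x)\,\ell_1 = x + \chi(v_{-1} - 2v_0, x)\,\ell_1.
\]
Therefore the element $\xi = E_1 E_0^2 E_{-1}^{-1} E_0^{-2}$ acts on $\Pi^\perp$ by
\[
\xi(x) = x + \chi(y, x)\,\ell_1, \qquad y = v_1 - 2v_0 + v_{-1} = h^2 + \ldots
\]
Since $y \in \Pi^\perp$, the element $\xi$ lies in $U$.

The space $\Pi^\perp/\Pi$ has dimension $n-3 > 0$, so the abelianization of $U$ is
\[
\Hom(\Pi^\perp/\Pi, \Pi) \cong (\Pi^\perp/\Pi) \otimes \Pi.
\]
The image of $\xi$ in it is $y \otimes \ell_1$, and the image of $E_0 \xi E_0^{-1}$ is $y \otimes (\ell_1 + \ell_0)$. Conjugating further by $\exp(kh)$, we find that the span of the image of $\Gamma \cap U$ contains $\exp(kh)y \otimes \Pi$ for all $k$. The classes $\exp(kh)y$ span $h^2 V = \Pi^\perp$. Thus $\Gamma \cap U$ is Zariski dense in the abelianization of $U$, and hence in $U$. Being discrete, it is a lattice in $U(\R)$ \cite[Th.~2.1]{Rag}.

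\emph{Step 3: Zariski density.} Let $\tau = \tau_{v_1}\tau_{v_0} \in \Gamma$. For $x \in \Pi$ we have
\[
\tau(x) = x - a v_0 - a' v_1, \qquad a = \chi(v_0, x), \quad a' = \chi(v_1, x) - a\,\chi(v_1, v_0).
\]
The classes $v_0, v_1$ form a basis of $V/\Pi^\perp$. So $\tau(x) \in \Pi^\perp$ implies $a = a' = 0$, and then $x = 0$. This means that the stabilizers of $\Pi$ and $\tau(\Pi)$ are opposite parabolic subgroups, and hence $U$ and $\tau U \tau^{-1}$ generate $G$. By Step 2 the group $\Gamma \cap G$ is Zariski dense in $G$.

By Theorem~\ref{thm:bm}, $\Gamma \cap G$ is a lattice in $G(\R)$. It therefore has finite index in the discrete group $\Aut(V_\Z, \chi) \cap G$, which has index at most two in $\Aut(V_\Z, \chi)$.
\end{proof}

It remains to combine this computation with the curves from Section~\ref{sec:existence}.

\begin{theorem}[{= Theorem~\ref{thm:main intro}}]
\label{thm:main}
Let $X \subset \P$ be a very general Calabi--Yau complete intersection of dimension $n \geq 4$. Then:
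\begin{enumerate}
\item the image of $\Aut\,\Dbcoh(X)$ in $\OHdg(X)$ has finite index;
\item neither $\Aut\,\Dbcoh(X)$ nor the kernel of \eqref{eq:action} is finitely generated.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) For a very general $X$ the space $H^n_{\mathrm{prim}}(X, \Q)$ has no nonzero Hodge classes. For even $n$ this is the Noether--Lefschetz theorem \cite[Sec.~3.3]{Vo}, which applies because $h^{n,0}(X) \neq 0$. Hence every Hodge isometry preserves $V$ and its orthogonal complement $H^n_{\mathrm{prim}}(X, \Q)$. On the complement it acts by an automorphism of a polarized integral Hodge structure, and there are finitely many of those. So the restriction map $\OHdg(X) \to \Aut(V_\Z, \chi)$ has finite kernel. By Theorem~\ref{thm:curves} the variety $X$ contains nonresonant curves of degrees $6$, $7$ and $8$, and the claim follows from Proposition~\ref{prop:arithmetic}.

(2) We may assume that the coefficients of the equations of $X$ are algebraically independent over $\Q$. They define an embedding $K \subset \CC$, under which $X$ is the base change of the generic complete intersection. Every autoequivalence has a Fourier--Mukai kernel, unique up to isomorphism \cite{Or97}. The group $\Aut(\CC/K)$ acts on the kernels compatibly with convolution, and so it acts on $\Aut\,\Dbcoh(X)$ by group automorphisms. An element $\sigma$ sends $T_{I_C}$ to $T_{I_{\sigma(C)}}$.

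Suppose that $\Aut\,\Dbcoh(X)$ is finitely generated. The kernels of the generators are bounded complexes of coherent sheaves, so they are defined over some finitely generated extension $K' \subset \CC$ of $K$. Then $\Aut(\CC/K')$ fixes every autoequivalence. By Proposition~\ref{prop:spherical} it fixes every nonresonant curve $C \subset X$, and so every such curve is defined over $K'$. Since $\mY \to \A$ is \'etale, $C$ is also defined over $\overline{K}$. Thus all nonresonant curves are defined over $K' \cap \overline{K}$, which is a finite extension of $K$. This contradicts Theorem~\ref{thm:curves}.

Finally, the proof of (1) shows that the image of \eqref{eq:action} has a finitely generated subgroup of finite index. So this image is finitely generated, and the kernel cannot be.
\end{proof}

Suppose that $n$ is odd. Then $V$ is the rational numerical Grothendieck group of $X$, and $\chi$ induces a symplectic form on $V^\vee$. Put
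\[
\mathcal{D}^{\pm} = \{ Z \in \Hom(V, \CC) : \pm\chi(\mathrm{Re}\, Z, \mathrm{Im}\, Z) > 0 \}.
\]

\begin{corollary}
\label{cor:stability}
Let $X$ be a general Calabi--Yau hypersurface of odd dimension $n \geq 5$. For at least one choice of the sign, almost every point of $\mathcal{D}^\pm$ is the central charge of a numerical stability condition on $\Dbcoh(X)$ with the support property.
\end{corollary}

\begin{proof}
Such stability conditions exist on the category of graded matrix factorizations of the equation of $X$ \cite{ALT}, which is equivalent to $\Dbcoh(X)$ \cite{Or09}. By \cite{Br} their central charges form an open subset of $\Hom(V, \CC)$, so this subset meets one of the two sets $\mathcal{D}^\pm$. It is invariant under $\mathrm{GL}_2^+(\R)$ and under the lattice $\Gamma \subset \mathrm{Sp}_{n+1}(\R)$ given by Theorem~\ref{thm:curves} and Proposition~\ref{prop:arithmetic}. We have
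\[
\mathcal{D}^\pm/\mathrm{GL}_2^+(\R) \cong \mathrm{Sp}_{n+1}(\R)/\big(\mathrm{Sp}_2(\R) \times \mathrm{Sp}_{n-1}(\R)\big).
\]
The stabilizer is closed and noncompact, so $\Gamma$ acts ergodically on this space by Moore's theorem \cite[Th.~2.2.6]{Zi}. A nonempty invariant open subset therefore has full measure.
\end{proof}

\end{document}
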